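\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Dinaburg--Sinai theorem for Liouvillean frequency vectors]{The Sharp Arithmetic Scale for the Dinaburg--Sinai Theorem for Multi-frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, on the scale of iterated exponentials, which bounds on the small divisors of a frequency vector guarantee that small analytic quasi-periodic potentials keep nearly all of the absolutely continuous spectrum. Every bound with one exponential does, for any number of frequencies. With two or more frequencies, no bound with two exponentials does.
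\end{abstract}
\maketitle

\section{\textbf{Introduction}}
We study the operators on $\ell^2(\Z)$ given by
\begin{equation}
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n,
\end{equation}
where $\theta\in\T^d=\R^d/\Z^d$, the potential $V$ is real analytic, and the frequency $\alpha\in\T^d$ is rationally independent.\footnote{This means $\|k\cdot\alpha\|>0$ for all $k\in\Z^d\setminus\{0\}$, where $\|x\|=\dist(x,\Z)$. We call $\alpha$ {\it Diophantine} if $\|k\cdot\alpha\|\geq\kappa|k|^{-\tau}$ for some $\kappa,\tau>0$ and all $k\neq0$. The remaining notation is explained in Section 2.}

Let $\cZ_{V,\alpha}$ be the set of energies at which the Lyapunov exponent vanishes. For every $\theta$, it is an essential support of the absolutely continuous spectrum \cite{kotani,ls}. For $V=0$ it equals $[-2,2]$. We say that $\alpha$ has the {\it Dinaburg--Sinai property} if, for every $h>0$,
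$$
|\cZ_{V,\alpha}|\to4\quad\text{as }\|V\|_h\to0 .
$$
Diophantine vectors have this property \cite{ds,e1}. For $d=1$, Avila, Fayad and Krikorian \cite{afk} proved that every irrational number has it. For $d\geq2$ some arithmetic condition is needed, as shown by an example of Avila and Jitomirskaya reported in \cite{hwz}. The question is then how fast the function
$$
\Omega(K)=\Omega_\alpha(K)=\max_{0<|k|\leq K}\|k\cdot\alpha\|^{-1}
$$
may grow.

The closest earlier result is due to Hou, Wang and Zhou \cite{hwz}. They obtained absolutely continuous spectrum when $\alpha$ has a single Liouvillean coordinate. In their setting the denominators of $\alpha_1$ satisfy $\ln\ln q_{n+1}=O(\ln q_n)$, and all divisors with $(k_2,\dots,k_d)\neq0$ obey a Diophantine bound. For $d=2$ they also treated some specially constructed super-Liouvillean vectors. To our knowledge, the question was open for general vectors even under the bound $\Omega(K)\leq e^{CK}$.

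We answer it on the scale of iterated exponentials. Write $\ln_j$ and $\exp_j$ for the $j$-fold iterates. A nondecreasing unbounded function $\Phi\geq1$ has {\it level} $\ell\in\Z$ if
$$
\ln_{j+\ell}\Phi(x)\sim\ln_jx\quad(x\to\infty)
$$
for some $j$, and hence for all larger $j$. Every function tending to infinity that is built from $\exp$, $\ln$ and algebraic operations has a level \cite{ros}. For $U\geq1$ and $0<\delta<1$,
\begin{align*}
&e^{Ux},\quad \exp(x^U),\quad \exp_2((\ln x)^U) &&\text{have level }1,\\
&\exp_2(\delta x),\quad \exp_2(x^\delta),\quad \exp_3((\ln x)^\delta) &&\text{have level }2.
\end{align*}

Let $\mu_\theta$ be the sum of the spectral measures of $\delta_0$ and $\delta_1$. Our main results are the following.

\begin{Theorem}\label{main}
Let $d\geq1$. Assume that $\Omega_\alpha(K)\leq\Phi(K)$ for large $K$, where $\Phi$ has level at most $1$. For any $h,\eta>0$ there are $\epsilon_0,C>0$ with the following property. If $\|V\|_h<\epsilon_0$, there is a compact set $\cG\subset\cZ_{V,\alpha}$ with $|\cG|>4-\eta$ such that, for every $E\in\cG$, the Schr\"odinger cocycle is $C^\infty$ conjugate to a cocycle of rotations, and
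$$
\mu_\theta(E-\epsilon,E+\epsilon)\leq C\epsilon\qquad\text{for all }\theta\in\T^d,\ \epsilon>0 .
$$
\end{Theorem}

\begin{Theorem}\label{counter}
Let $d\geq2$ and let $\Phi$ have level at least $2$. There is a dense set of rationally independent $\alpha\in\T^d$ with $\Omega_\alpha(K)\leq\Phi(K)$ for large $K$, each admitting real trigonometric polynomials $V_j$ such that
$$
\|V_j\|_h\to0\ \text{ for every }h>0,\qquad |\cZ_{V_j,\alpha}|\to0 .
$$
\end{Theorem}

\begin{Corollary}
Let $d\geq2$ and let $\Phi$ have level $\ell$. The Dinaburg--Sinai property holds for all $\alpha$ with $\Omega_\alpha(K)\leq\Phi(K)$ for large $K$ if and only if $\ell\leq1$.
\end{Corollary}

\begin{Remark}
Theorem \ref{main} covers the first class of frequencies of \cite{hwz}, and needs no assumption on the directions of the resonances. Theorem \ref{counter} shows that even $\ln\ln\Omega(K)=o(K)$ is not sufficient.
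\end{Remark}

\begin{Remark}
We do not claim that the sets $\cZ_{V_j,\alpha}$ are empty. We also do not decide the case of bounds that have no level, such as fractional iterates of $\exp$.
\end{Remark}

We now review the work on which the proofs build. Zhao \cite{zhao} proved sharp H\"older continuity of $\mu_\theta$ for small potentials and Diophantine vectors. His idea was to feed quantitative KAM conjugacies, which are available for any number of frequencies, into the estimate of Avila and Jitomirskaya \cite{aj} for $\mu_\theta$ in terms of sums of transfer matrices. The bound on $\mu_\theta$ in Theorem \ref{main} follows this route, but the Diophantine scheme of \cite{ccyz} used in \cite{zhao} has to be replaced. We remove the non-resonant terms in one step, as in \cite{hy,ccyz}. We then let the analytic strip shrink to absorb the divisors $\|k\cdot\alpha\|$, as in \cite{kwyz,hwz}. The new ingredient is Lemma \ref{scales}. It uses linear dependence in $\Z^d$ instead of continued fractions to find scales at which the iteration closes.

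It is known that a slow modulation can create localized states or destroy absolutely continuous spectrum by moving gaps across the energy axis; see Bourgain \cite{bourgain}, Fedotov and Klopp \cite{fk}, Last \cite{last}, and the periodic approximation results of Shamis \cite{shamis}. An analytic potential supplies a modulation of size only $e^{-c|k|}$ at a resonance $k$, and this suggests a doubly exponential threshold. The new point in Theorem \ref{counter} is that a first resonance amplifies the modulation at a second one far beyond this size.

Section 2 contains notation and preparatory results. The KAM iteration is carried out in Section 3. Theorems \ref{main} and \ref{counter} are proved in Sections 4 and 5. The Appendix contains the single KAM step.

\section{\textbf{Preliminary}}
We put $|k|=\sum|k_i|$ for $k\in\Z^d$, and use the maximum norm for phases and frequencies. For analytic $f$ on $\T^d$ let
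$$
\|f\|_r=\sup_{|\Im\theta|<r}\|f(\theta)\|,\qquad |f|_r=\sum_k\|\hat f(k)\|e^{2\pi|k|r},
$$
and let $\|f\|_0$ be the supremum on $\T^d$. The norm $|\cdot|_r$ is submultiplicative, and
\begin{equation}\label{norms}
\|f\|_r\leq|f|_r\leq C_d\,r^{-d}\|f\|_{2r}\qquad(0<r\leq1).
\end{equation}
We write $f^*(\theta)=\overline{f(\bar\theta)}$ for scalar $f$. The truncation to the modes $|k|\leq K$ is denoted by $\mathcal T_K$.

\subsection{Cocycles, Lyapunov exponent and rotation number}
The Schr\"odinger cocycle is given by
$$
S_E^V(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix}.
$$
For $n\geq1$ its iterates are
$$
\cA_n(\theta)=S^V_E(\theta+(n-1)\alpha)\cdots S^V_E(\theta),\qquad\cA_{-n}(\theta)=\cA_n(\theta-n\alpha)^{-1}.
$$
The Lyapunov exponent is $L(E)=\lim\frac1n\int\ln\|\cA_n\|\,d\theta$. The integrated density of states $N$ is the distribution function of $\frac12\int\mu_\theta\,d\theta$, and we use the same letter for this measure. It is continuous, and the Thouless formula $L(z)=\int\ln|x-z|\,dN(x)$ holds on $\C$.

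Let $R_\varrho$ be the rotation by the angle $2\pi\varrho$. A continuous map $A:\T^d\to SL(2,\R)$ homotopic to the identity has a fibered rotation number $\rho(\alpha,A)\in\R/\Z$ \cite{jm}. It is invariant under conjugacies homotopic to the identity, and
\begin{equation}\label{rot}
\|\rho(\alpha,A)-\varrho\|\leq C\|A-R_\varrho\|_0 .
\end{equation}
For Schr\"odinger cocycles, $\rho(E)\in[0,\frac12]$ and $N(E)=1-2\rho(E)$. We set
$$
DC_\alpha(\gamma,\tau)=\{\rho:\ \|2\rho-k\cdot\alpha\|\geq\gamma(1+|k|)^{-\tau}\text{ for all }k\in\Z^d\}.
$$

\subsection{Spectral measures and transfer matrices}
\begin{Proposition}[\cite{aj}; see {\cite[Proposition 2.1]{zhao}}]\label{P}
Let
$$
P_k=\sum_{j=1}^k\cA_{2j-1}(\theta+\alpha)^T\cA_{2j-1}(\theta+\alpha),\qquad\epsilon_k=(4\det P_k)^{-1/2}.
$$
Then $\mu_\theta(E-\epsilon_k,E+\epsilon_k)\leq C\epsilon_k^2\|P_k\|$, where $C$ is an absolute constant.
\end{Proposition}

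By Kotani theory \cite{kotani,des}, for almost every $E\in\cZ_{V,\alpha}$ there is a measurable $B:\T^d\to SL(2,\R)$ such that
$$
B(\theta+\alpha)^{-1}S_E^V(\theta)B(\theta)\in SO(2,\R),\qquad\int\|B\|^2d\theta\leq4\pi N'(E).
$$
Since $\|\cA_n(\theta)\|\leq\|B(\theta+n\alpha)\|\,\|B(\theta)\|$, this gives
\begin{equation}\label{kot}
\int_{\cZ_{V,\alpha}}\int_{\T^d}\|\cA_n(\theta)\|\,d\theta\,dE\leq4\pi\qquad\text{for all }n .
\end{equation}

\begin{Proposition}\label{ct}
Let $H_v$ be the Schr\"odinger operator with potential $v$, where $\|v\|_\infty\leq1$. Let $|E|\leq3$ and $0<\gamma<1$. Assume that $\dist(E,\sigma(H_v))\geq\gamma$, and that $|V(\theta+l\alpha)-v_l|\leq\gamma/2$ for $|l|\leq n$. Then
$$
\|\cA_n(\theta+\alpha)\|+\|\cA_{-n}(\theta)\|\geq c\gamma e^{c\gamma n},
$$
where $c>0$ is an absolute constant.
\end{Proposition}
\begin{proof}
Replace $v_l$ by $V(\theta+l\alpha)$ for $|l|\leq n$. The new operator $H$ has no spectrum within $\gamma/2$ of $E$. By the Combes--Thomas estimate \cite{aw}, $u=(H-E)^{-1}\delta_0$ satisfies $|u_l|\leq C\gamma^{-1}e^{-c\gamma|l|}$. The equation at $l=0$ shows that one of the vectors $(u_1,u_0)$ and $(u_0,u_{-1})$ has norm at least $c$. The two matrices map these vectors to $(u_{n+1},u_n)$ and $(u_{-n},u_{-n-1})$, respectively. The claim follows because $\|A^{-1}\|=\|A\|$ in $SL(2,\R)$.
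\end{proof}

\subsection{Periodic operators}\label{per}
For a $q$-periodic potential, let $\Delta(E)$ be the trace of the transfer matrix over a period. The spectrum is $\{|\Delta|\leq2\}$, and outside it $|\Delta|=2\cosh(qL)$. For $0<i<q$, the $i$-th closed gap is the set $\{N=i/q\}$, which may be a point. Its endpoints are consecutive eigenvalues of the $q\times q$ matrix with periodic or with antiperiodic boundary conditions. They are therefore $1$-Lipschitz functions of the potential in the supremum norm. The function $w(z)=\int\ln(x-z)\,dN(x)$ is holomorphic in $\Im z>0$. It extends continuously to $\R$, with $w(E)=L(E)-i\pi N(E)$.

We also use Minami's estimate \cite{minami,gv}. Let $H$ be a Hermitian $q\times q$ matrix, and let $v_1,\dots,v_q$ be i.i.d.\ with density at most $\varrho$. Then, for every interval $J$,
\begin{equation}\label{min}
\mathbb P\{H+\operatorname{diag}(v)\text{ has at least two eigenvalues in }J\}\leq C(\varrho q|J|)^2 .
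\end{equation}

\subsection{Arithmetic preparations}
Three facts follow directly from the definition of level. Positive powers of $x$ have level $0$. Levels add under composition. A function of higher level eventually exceeds any function of lower level.

\begin{Lemma}\label{scales}
Under the assumption of Theorem \ref{main}, there is a sequence $K_n\to\infty$ such that
\begin{equation}\label{star}
\Omega(K_n)^4\leq K_{n+1}\leq\exp(K_n^{1/4}).
\end{equation}
\end{Lemma}
\begin{proof}
There is $m\geq3$ such that $\ln_{m+1}\Omega(x)\leq\ln_mx+1$ for large $x$. With $X(t)=\exp_m(t)$, this reads $\ln\Omega(X(t))\leq X(t+1)$. Call $t$ {\it good} if $\ln\Omega(X(t))\leq X(t-2)$.

We claim that, for large $t_0$, one of the points $t_i=t_0+4i$, $0\leq i\leq d$, is good. Otherwise there are $k_i\in\Z^d$ with $0<|k_i|\leq X(t_i)$ such that $\omega_i=\|k_i\cdot\alpha\|$ satisfies
$$
e^{-X(t_i+1)}\leq\omega_i<e^{-X(t_i-2)} .
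$$
These $d+1$ vectors are linearly dependent. By Cramer's rule there is a nontrivial integer relation $\sum c_ik_i=0$ with
$$
|c_i|\leq d!\,X(t_d)^d\leq e^{X(t_0-3)}.
$$
Let $i$ be the least index with $c_i\neq0$. Since $|c_i|\omega_i<\frac12$, we obtain
$$
\omega_i\leq\|c_ik_i\cdot\alpha\|\leq\sum_{j>i}|c_j|\omega_j\leq d\,e^{X(t_0-3)-X(t_i+2)}<e^{-X(t_i+1)} .
$$
This contradiction proves the claim.

Start from a large good $s_0$, and choose inductively a good point
$$
s_{n+1}\in[e^{s_n-2}+1,\ e^{s_n-2}+1+4d].
$$
Put $K_n=X(s_n)$. Since $m\geq3$, we have $X(s+1)\geq X(s)^4$ for large $s$. Hence
$$
\Omega(K_n)^4\leq X(e^{s_n-2})^4\leq K_{n+1}.
$$
Finally, $s_{n+1}\leq e^{s_n-1}$ gives $\ln K_{n+1}\leq X(s_n-1)\leq K_n^{1/4}$.
\end{proof}

\section{Quantitative rotations reducibility}
From now on, the only property of $\alpha$ needed for Theorem \ref{main} is \eqref{star}.

\begin{Proposition}\label{red}
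Assume \eqref{star}, and let $h,\tau>0$ and $0<\gamma\leq1$. There are $\epsilon_*,C>0$ with the following property. Let $A:\T^d\to SL(2,\R)$ be analytic, with $\|A-R_\varrho\|_h\leq\epsilon\leq\epsilon_*$ for some $\varrho\in\R$, and with $\rho(\alpha,A)\in DC_\alpha(\gamma,\tau)$. Then there is $B\in C^\infty(\T^d,SL(2,\R))$ such that
$$
B(\theta+\alpha)^{-1}A(\theta)B(\theta)\in SO(2,\R),\qquad\|B-I\|_0\leq C\sqrt\epsilon .
$$
\end{Proposition}
\begin{proof}
A constant unitary conjugation identifies $SL(2,\R)$ with $SU(1,1)$, and $R_\varrho$ with
$$
D_\varrho=\operatorname{diag}(e^{2\pi i\varrho},e^{-2\pi i\varrho}).
$$
Let $M_0$ correspond to $A$, and put $\rho=\rho(\alpha,A)$ and $r_0=\frac12\min(h,1)$. By \eqref{norms} and \eqref{rot},
$$
|M_0-D_\rho|_{r_0}\leq\delta_0:=C\epsilon .
$$

Discarding finitely many terms, we may assume that $K_0$ is large in terms of $d,h,\gamma,\tau$. Define
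$$
r_{n+1}=\frac{r_n}{4\Omega(K_n)},\qquad\delta_{n+1}=\delta_ne^{-\sqrt{K_n}} .
$$
Dirichlet's theorem and \eqref{star} give $K_n\leq\Omega(K_n)\leq K_{n+1}^{1/4}$. By induction, $r_n\geq K_n^{-1/2}$ for all $n$. Using $K_{n+1}\leq\exp(K_n^{1/4})$, we then find
$$
C_0r_{n+1}^{-d}e^{-\pi K_nr_n}\leq e^{-\sqrt{K_n}},\qquad \delta_{n+1}\leq c_0\gamma^2(1+K_{n+1})^{-2\tau},
$$
where $c_0,C_0$ are the constants of Proposition \ref{step}. We choose $\epsilon_*$ so that $\delta_0\leq c_0\gamma^2(1+K_0)^{-2\tau}$ as well.

Proposition \ref{step} can now be applied repeatedly. It produces $U_n$, $\psi_n$ and
$$
M_{n+1}=(U_nD_{\psi_n})(\cdot+\alpha)^{-1}M_nU_nD_{\psi_n},
$$
with $|M_n-D_\rho|_{r_n}\leq\delta_n$ and $\|U_n-I\|_{r_n}\leq C_0\sqrt{\delta_n}$.

The rotations $D_{\psi_n}$ need not converge, so we move them aside. Let
$$
\Theta_n=\sum_{i<n}\psi_i,\qquad\tilde U_n=D_{\Theta_n}U_nD_{\Theta_n}^{-1}.
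$$
For $|\Im\theta|<r_n$, estimate \eqref{impsi} gives
$$
|\Im\Theta_n|\leq\sum_{i<n}\frac{r_n}{4r_{i+1}}\leq\frac12 .
$$
Thus $\|\tilde U_n-I\|_{r_n}\leq C\sqrt{\delta_n}$. For $n\geq1$ we have
$$
r_n^{-1}\leq\exp(K_{n-1}^{1/4}),\qquad\delta_n\leq\delta_0\exp(-K_{n-1}^{1/2}).
$$
By the Cauchy estimates, $B_n=\tilde U_0\cdots\tilde U_{n-1}$ converges in $C^\infty$ to a map $B$ with $\|B-I\|_0\leq C\sqrt{\delta_0}$. Moreover,
$$
B_n(\cdot+\alpha)^{-1}M_0B_n=D_{\Theta_n(\cdot+\alpha)}M_nD_{\Theta_n}^{-1}.
$$
On $\T^d$, the off-diagonal entries of this matrix are $O(\delta_n)$. The limit is therefore a diagonal element of $SU(1,1)$, that is, a rotation.
\end{proof}

\section{Proof of Theorem \ref{main}}
It is enough to obtain $|\cG|\geq4-C_d\eta$ for small $\eta$. Let
$$
J=[-2+\eta,2-\eta],\qquad\cG=\{E\in J:\ \rho(E)\in DC_\alpha(\eta,d+1)\}.
$$
The set $\cG$ is compact. The map $E\mapsto N(E)=1-2\rho(E)$ sends $dN$ to Lebesgue measure, so
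\begin{equation}\label{badN}
N(J\setminus\cG)\leq C_d\eta .
\end{equation}
Below, $o(1)$ denotes a quantity that tends to $0$ with $\|V\|_h$, uniformly in $E\in\cG$. We write $N_0$ for the free density of states, so that $N_0'(E)=(\pi\sqrt{4-E^2})^{-1}$.

\medskip\noindent\textbf{STEP 1: The conjugacy.}
For $E=2\cos2\pi\varrho\in J$ with $0<\varrho<\frac12$, the matrix
$$
Y=\frac1{\sqrt{\sin2\pi\varrho}}\begin{pmatrix}\cos2\pi\varrho&-\sin2\pi\varrho\\1&0\end{pmatrix}
$$
satisfies $Y^{-1}S_E^0Y=R_\varrho$. By Lemma \ref{scales}, Proposition \ref{red} applies to $Y^{-1}S_E^VY$ when $E\in\cG$ and $\|V\|_h$ is small. It gives a smooth conjugacy $B=Y(I+o(1))$ of $S_E^V$ to rotations. Hence $\|\cA_n(\theta)\|\leq C_1$ for all $n$ and $\theta$, where $C_1$ depends only on $\eta$. In particular, $\cG\subset\cZ_{V,\alpha}$.

\medskip\noindent\textbf{STEP 2: Estimation of $\mu_\theta$.}
For $E\in\cG$ we have $C_1^{-2}k\leq P_k\leq C_1^2k$, and so
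$$
\frac1{2C_1^2k}\leq\epsilon_k\leq\frac{C_1^2}{2k}.
$$
For small $\epsilon$, apply Proposition \ref{P} with $k=\lfloor(2C_1^2\epsilon)^{-1}\rfloor$. This gives $\mu_\theta(E-\epsilon,E+\epsilon)\leq C\epsilon$. For the remaining $\epsilon$ the bound is trivial. It follows that all $\mu_\theta$, and hence $dN$, are absolutely continuous on $\cG$.

\medskip\noindent\textbf{STEP 3: Estimation of $|\cG|$.}
We bound $N'$ in terms of the conjugacy, as suggested by a formula in \cite{afk}. For $E\in\cG$,
$$
B(\theta+\alpha)^{-1}S^V_{E+i\epsilon}(\theta)B(\theta)=R_{\phi(\theta)}\big(I-i\epsilon B(\theta)^{-1}e_2e_1^TB(\theta)\big).
$$
The matrix $B^{-1}e_2e_1^TB$ is nilpotent, with norm
$$
b=B_{11}^2+B_{12}^2=(1+o(1))\,2\pi N_0'(E).
$$
The right side above therefore has norm at most $e^{\epsilon b/2}$. Thus
$$
L(E+i\epsilon)\leq(1+o(1))\pi N_0'(E)\,\epsilon .
$$
On the other hand, $L(E)=0$ and the Thouless formula give
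$$
L(E+i\epsilon)=\int_0^\infty\frac{N(E+\epsilon s)-N(E-\epsilon s)}{s(1+s^2)}\,ds .
$$
By Fatou's lemma, $N'(E)\leq(1+o(1))N_0'(E)$ at each point of $\cG$ where $N$ is differentiable.

Now $N\to N_0$ uniformly as $\|V\|_0\to0$. By Step 2 and \eqref{badN},
$$
N_0(\cG)\geq N(\cG)-o(1)\geq N_0(J)-C_d\eta-o(1).
$$
Since $N_0'\geq1/(2\pi)$, we conclude that $|J\setminus\cG|\leq2\pi C_d\eta+o(1)$. This proves Theorem \ref{main}. As $|\cZ_{V,\alpha}|\leq4+2\|V\|_0$, the Dinaburg--Sinai property follows. \qed

\section{Proof of Theorem \ref{counter}}
Theorem \ref{counter} is a consequence of the following lemma.

\begin{Lemma}\label{key}
Let $d\geq2$, and let $\Phi$ have level $2$ with $\Phi(x)\leq\exp(e^x)$. Let $\alpha^0$ be Diophantine, with $\|k\cdot\alpha^0\|\geq b/\Phi(|k|)$ for all $k\neq0$. Let $0<b'<b$, $h>0$ and $0<\eta<\frac12$. Then there are a real trigonometric polynomial $V$ with $\|V\|_h<\eta$, and a closed cube $\cB$ in the $\eta$-neighborhood of $\alpha^0$, such that:
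\begin{enumerate}
\item[(i)] $|\cZ_{V,\alpha}|<5\eta$ for every rationally independent $\alpha\in\cB$;
\item[(ii)] the interior of $\cB$ contains a Diophantine vector $\alpha^1$ such that $\|k\cdot\alpha^1\|\geq b'/\Phi(|k|)$ for all $k\neq0$.
\end{enumerate}
\end{Lemma}

\noindent\textbf{Proof of Theorem \ref{counter}:}
The function $\tilde\Phi=\min(\Phi^{1/2},\exp_2)$ has level $2$. Every Diophantine $\alpha^0$ satisfies the hypothesis of the lemma for $\tilde\Phi$ and some $b>0$. Apply the lemma repeatedly, with constants $b_j$ decreasing to $b/2$, with $h_j=j$, and with $\eta_j\to0$ so fast that the cubes are nested.

The centers converge to a vector $\alpha$ that lies in all the cubes and is as close to $\alpha^0$ as we wish. It is also the limit of the vectors given by (ii), so $\|k\cdot\alpha\|\geq b/(2\tilde\Phi(|k|))$ for all $k\neq0$. Hence $\alpha$ is rationally independent and $\Omega_\alpha(K)\leq\Phi(K)$ for large $K$. The potentials $V_j$ have the required properties by (i). \qed

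\medskip\noindent\textbf{Proof of Lemma \ref{key}:}
Let $\tau_0$ be a Diophantine exponent of $\alpha^0$, and put
$$
\vartheta=\frac1{\tau_0+d+3},\qquad\Psi=\ln\Phi,\qquad J=\{E:\ \eta\leq|E|\leq2-\eta\}.
$$
Let $K$ be a large integer. All constants below are independent of $K$ and of $E\in J$. Define
$$
a=e^{-K^2},\qquad D=2\lceil e^{K^3}\rceil,\qquad g=e^{-D^2},\qquad Q=\big\lceil\exp\sqrt{\Psi(K^\vartheta)}\big\rceil ,
$$
and fix a prime $M\in[e^{D^3},2e^{D^3}]$. The function $\Psi$ has level $1$ and $\Psi(x)\leq e^x$. Hence, for every fixed $C$ and large $K$,
\begin{equation}\label{sizes}
a^{-C}\leq D,\qquad D^C\leq Q\leq e^D,\qquad CKQ\leq\Phi(K^\vartheta).
\end{equation}
The proof has six steps.

\medskip\noindent\textbf{STEP 1: A frequency with two resonances.}
Let $p=\lfloor K\alpha_1^0\rfloor$ and $\beta_1'=(p+1/Q)/K$. Choose $\beta_i'$ within $1/K$ of $\alpha_i^0$, for $2\leq i\leq d$, so that
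\begin{equation}\label{gen}
\|k\cdot\beta'\|\geq K^{-d}|k|^{-d-1}\qquad\text{whenever }(k_2,\dots,k_d)\neq0 .
\end{equation}
This is possible because the excluded subset of $\T^{d-1}$ has measure $O(K^{-d})$.

Put $X=\lceil a^{-3}\rceil$. By Dirichlet's theorem and \eqref{gen}, some $1\leq m_0\leq X$ satisfies
$$
K^{-d}X^{-d-1}\leq\|m_0\beta_2'\|\leq1/X.
$$
Taking steps of length $m_0$ and using \eqref{sizes}, we see that
\begin{equation}\label{dense}
\text{any $D/2$ consecutive multiples of $\beta_2'$ are $a^3$-dense in $\T$.}
\end{equation}
In particular, there are integers $p'$ and $1\leq n\leq D/2$ with $|p'-n\beta_2'-a/(2\pi)|\leq a^3$. Let $j=\lfloor Q(p'-n\beta_2')\rfloor$, and set
$$
\beta_1=\beta_1'+\frac nM,\qquad\beta_2=\frac{p'-j/Q}n-\frac{jK}M,\qquad\beta_i=\beta_i'\quad(i>2).
$$
Then $|\beta-\beta'|\leq2/Q$. With $\omega=K\beta_1-p$ we have
\begin{equation}\label{res}
\omega=\frac{1+o(1)}Q,\qquad j\omega=\frac a{2\pi}+O(a^3),\qquad j\omega+n\beta_2\in\Z .
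\end{equation}

The potential will depend only on $(\theta_1,\theta_2)$, so in Steps 2--4 we regard $\beta$ as a point of $\T^2$. By \eqref{res}, the vector $k_*=(jK,n)$ satisfies $k_*\cdot\beta\in\Z$. The order $q$ of $\beta$ in $\T^2$ satisfies $M\leq q\leq MKQn$. Thus
$$
e^{D^3}\leq q\leq e^{2D^3}.
$$

\medskip\noindent\textbf{STEP 2: Estimation of an oscillatory sum.}
For $t\in\T$, let $H_t$ be the Schr\"odinger operator with potential $a\cos2\pi(t+l\omega)$, $l\in\Z$. Put $G_t=(H_t-z)^{-1}$ and
$$
T_m(z)=\sum_{l\in\Z}e^{-2\pi iml\beta_2}\int_\T G_t(0,l)^2e^{-2\pi ijt}\,dt .
$$
We claim that
\begin{equation}\label{claim}
\max_{D<m\leq3D/2}|T_m(E+12i\omega)|\geq1\qquad\text{for every }E\in J .
\end{equation}

Let $z=E+12i\omega$. Define $\kappa_z(t)$ by
$$
2\cos\kappa_z(t)=z-a\cos2\pi t,\qquad-\pi<\Re\kappa_z<0 .
$$
Write $\kappa=\kappa_E$. Define $\kappa_*\in(-\pi,0)$ by $2\cos\kappa_*=E$, and put $\sigma=|\sin\kappa_*|$. The following expansions hold together with their derivatives in $t$:
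\begin{equation}\label{kappa}
\kappa(t)=\kappa_*-\frac{a\cos2\pi t}{2\sigma}+O(a^2),\qquad\kappa_z=\kappa+\frac{6i\omega}{|\sin\kappa|}+O(\omega^2).
\end{equation}

We first approximate the Green function. For $l\leq l'$, put $t_l=t+l\omega$ and define a symmetric kernel by
$$
\tilde G_t(l,l')=\frac{\exp\big(i\omega^{-1}\int_{t_l}^{t_{l'}}\kappa_z\big)}{2i\sqrt{\sin\kappa_z(t_l)}\sqrt{\sin\kappa_z(t_{l'})}} ,
$$
with a continuous branch of the square root. Expand $(H_t-z)\tilde G_t$ in $\omega$ by Taylor's formula. Off the diagonal, the terms of first order cancel because $y=(\sin\kappa_z)^{-1/2}$ solves
$$
\kappa_z'\cos\kappa_z+2(y'/y)\sin\kappa_z=0.
$$
On the diagonal, those from the two neighbors cancel each other. Since $\Im\kappa_z\geq4\omega$, we get
$$
(H_t-z)\tilde G_t=I+\mathcal E,\qquad|\mathcal E(l,l')|\leq C\omega^2e^{-4\omega|l-l'|}.
$$
Right multiplication by $\mathcal E$ has norm $O(\omega)$ on kernels with the norm $\sup|\cdot|\,e^{2\omega|l-l'|}$. The Neumann series for $G_t=\tilde G_t(I+\mathcal E)^{-1}$ therefore gives
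$$
|G_t(0,l)-\tilde G_t(0,l)|\leq C\omega e^{-2\omega|l|}.
$$
So replacing $G_t$ by $\tilde G_t$ changes $T_m$ by $O(1)$.

By \eqref{dense}, we can choose $m\in(D,3D/2]$ and $\xi=\kappa_*+a/4+O(a^3)$ such that $e^{2\pi im\beta_2}=e^{2i\xi}$. For fixed $t$, the sums over $l\geq0$ and over $l\leq0$ both have the form $\sum_{l\geq0}A(l)e^{i\phi(l)}$, where $\phi$ is real and
$$
|A^{(i)}(x)|\leq C\omega^ie^{-\omega x},\qquad|\phi^{(i+1)}(x)|\leq C\omega^i\qquad(i=0,1,2).
$$
Apply Poisson summation. If $|\phi'-2\pi\nu|\geq c$, two integrations by parts show that the $\nu$-th integral equals
$$
\frac{iA(0)e^{i\phi(0)}}{\phi'(0)-2\pi\nu}+O\Big(\frac\omega{1+\nu^2}\Big).
$$
The symmetric sum of such terms is bounded. For $l\leq0$ we have $\phi'=2(\kappa+\xi)=4\kappa_*+O(a)$. This stays away from $2\pi\Z$ because $E\in J$, so that part of the sum is $O(1)$. For $l\geq0$ we have $\phi'=2(\kappa-\xi)=O(a)$, and only $\nu=0$ remains.

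Substituting $s=t+l\omega$ and putting $\Lambda=a/\omega$, we arrive at
$$
T_m=\frac1\omega\int_0^1\!\!\int_t^\infty\mathfrak a(t,s)e^{i\Lambda f(t,s)}\,ds\,dt+O(1),
$$
where
$$
f(t,s)=\frac2a\int_t^s(\kappa-\xi)-\frac{2\pi j\omega}at .
$$
The integrand is invariant under $(t,s)\mapsto(t+1,s+1)$. By \eqref{kappa}, each derivative of $\mathfrak a$ is $O(e^{-(s-t)})$, and
$$
|\mathfrak a(t,s)|=\frac{1+O(a)}{4\sigma^2}\,e^{-(12/\sigma+O(a))(s-t)} .
$$
By \eqref{res} and \eqref{kappa}, up to errors that are $O(a)$ in every $C^r$ norm,
$$
\partial_tf=\frac{\cos2\pi t}\sigma-\frac12,\qquad\partial_sf=-\frac{\cos2\pi s}\sigma-\frac12 .
$$

Let $t_0\in[\frac16,\frac14)$ solve $\cos2\pi t_0=\sigma/2$. Up to $O(a)$, the critical points of $f$ are
$$
t=\pm t_0,\qquad s=\pm(\tfrac12-t_0)\pmod1 ,
$$
with independent signs. They are uniformly nondegenerate, and their Hessian determinants have the same modulus up to $O(a)$. One of them has $s-t=\frac12-2t_0\in[c,\frac16]$. All the others have $s-t\geq\frac12$, with at most four in each unit interval of values of $s-t$.

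Near the boundary $s=t$, the tangential derivative $(\partial_t+\partial_s)f$ is close to $-1$. Integration by parts in this periodic direction shows that the boundary region contributes $O(\Lambda^{-2})$. Elsewhere we apply the stationary phase formula \cite[Theorem 7.7.5]{hor}, with a partition of unity in $s-t$. Each critical point contributes a term of modulus
$$
2\pi\Lambda^{-1}|\mathfrak a|\,|\det f''|^{-1/2},
$$
and the total error is $O(\Lambda^{-2})$. Relative to the first critical point, the sum of the other contributions is at most
$$
\frac{4e^{-4}}{1-e^{-12}}+o(1)<\frac1{10}.
$$
Hence $|T_m|\geq c/(\omega\Lambda)-C=c/a-C$, which proves \eqref{claim}.

\medskip\noindent\textbf{STEP 3: The potential.}
We take $V=V_0+V_1+V_2$, where
$$
V_0=a\cos2\pi K\theta_1,\qquad V_1=2g\sum_{D<m\leq2D}x_m\cos2\pi m\theta_2 .
$$

To choose the $x_m$, fix an $\omega$-dense set of $O(Q)$ points $E_i\in J$, and put $z_i=E_i+12i\omega$ (here the factor $i$ is the imaginary unit). Let the $x_m$ be independent and uniform on $[0,1]$, and let
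$$
\Pi(z)=\sum_{D<m\leq2D-n}x_mx_{m+n}T_m(z).
$$
For each point $z_i$, take $m$ as in \eqref{claim}. Then $\Pi(z_i)$ is affine in $x_m$, and its slope is affine in $x_{m+n}$ with leading coefficient of modulus at least $1$. Hence $\mathbb P\{|\Pi(z_i)|\leq s\}\leq4\sqrt s$ for all $s>0$. Taking $s=Q^{-3}$, we can fix the $x_m$ so that
\begin{equation}\label{Pi}
|\Pi(z_i)|\geq Q^{-3}\qquad\text{at all the points }z_i .
\end{equation}

The term $V_2$ serves to open the gaps. Put
$$
\epsilon=e^{-q^2},\qquad\gamma=\epsilon^5.
$$
For $0\leq l<q$, choose $k_l\in\Z^2$ with $|k_l|\leq2q$ and $k_l\cdot\beta=l/q$ modulo $1$. With independent standard Gaussians $\zeta_l,\zeta_l'$, let
$$
V_2(\theta)=\epsilon\sum_{l=0}^{q-1}\big(\zeta_l\cos2\pi k_l\cdot\theta+\zeta_l'\sin2\pi k_l\cdot\theta\big).
$$
Computing covariances shows that, for each $\theta$, the $q$ values $V_2(\theta+l\beta)$ are independent Gaussians of variance $q\epsilon^2$.

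Let $\mathcal X\subset\T^2$ be the set of $\theta$ for which the periodic or the antiperiodic matrix of $H_{V,\beta,\theta}$ has two eigenvalues in $[-3,3]$ at distance less than $2\gamma$. Cover $[-3,3]$ by $O(1/\gamma)$ overlapping intervals of length $4\gamma$. Then \eqref{min} and Fubini's theorem give
$$
\mathbb E|\mathcal X|\leq Cq^2\gamma/\epsilon^2=Cq^2\epsilon^3.
$$
We can thus fix the Gaussians so that
\begin{equation}\label{X}
|\mathcal X|\leq\epsilon^2,\qquad\sum_l(|\zeta_l|+|\zeta_l'|)\leq q^2 .
\end{equation}
With these choices,
$$
\|V\|_h\leq ae^{2\pi hK}+2gDe^{4\pi hD}+\epsilon q^2e^{4\pi hq}\to0\qquad(K\to\infty).
$$
In particular, $V$ is $1$-Lipschitz for large $K$. Every gap of $H_{V,\beta,\theta}$ has length at least $2\gamma$ when $\theta\notin\mathcal X$.

\medskip\noindent\textbf{STEP 4: Most energies lie in a gap for some phase.}
Let $w(z,\theta)$, $L(E,\theta)$ and $N(E,\theta)$ be the quantities of Section \ref{per} for the $q$-periodic operator $H_{V,\beta,\theta}$. Define
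$$
F(z)=\int_{\T^2}w(z,\theta)e^{-2\pi ik_*\cdot\theta}\,d\theta .
$$
This function is holomorphic in the upper half-plane, continuous up to $\R$, and tends to $0$ at infinity. It is bounded by an absolute constant on $\R$, and hence everywhere.

Let $\operatorname{tr}$ denote the trace per site of a $q$-periodic operator. Put $t=K\theta_1$, and let $W$ be multiplication by $(V_1+V_2)(\theta+l\beta)$. At $z=z_i$ we have $\|G_t\|\leq Q$, so the resolvent expansion gives
$$
w=\operatorname{tr}\ln(H_t-z)+\operatorname{tr}(G_tW)-\tfrac12\operatorname{tr}(G_tW)^2+O\big((gDQ)^3\big).
$$
By \eqref{X}, the contribution of $V_2$ is absorbed in the error term. The first two terms then contain no mode $e^{2\pi in\theta_2}$, because $1\leq n\leq D/2$. They do not contribute to $F$.

Since $k_*\cdot\beta\in\Z$, in the third term we may replace the trace per site by the diagonal entry at the origin. This entry is
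$$
\sum_lG_t(0,l)^2\,V_1(\theta)V_1(\theta+l\beta).
$$
The coefficient of $e^{2\pi in\theta_2}$ in $V_1(\theta)V_1(\theta+l\beta)$ is
$$
g^2\sum_{D<m\leq2D-n}x_mx_{m+n}\big(e^{-2\pi iml\beta_2}+e^{2\pi i(m+n)l\beta_2}\big).
$$
The two exponentials contribute equally. To see this, change $l$ to $-l$, and use $G_t(0,-l)=G_{t-l\omega}(0,l)$ and $j\omega+n\beta_2\in\Z$. By \eqref{sizes} and \eqref{Pi} we obtain
\begin{equation}\label{F}
F(z_i)=-g^2\Pi(z_i)+O\big((gDQ)^3\big),\qquad|F(z_i)|\geq g^3 .
\end{equation}

Let $\mathcal S=\{E\in\R:\ |F(E)|\leq10/q\}$, and let $\varpi_i$ be its harmonic measure at $z_i$. Subharmonicity of $\ln|F|$ and \eqref{F} give
$$
-3D^2\leq C+\varpi_i\ln(10/q).
$$
Since $\ln q\geq D^3$, we get $\varpi_i\leq C/D$. By the formula for the Poisson kernel,
$$
|\mathcal S\cap[E_i-\omega,E_i+\omega]|\leq C\omega/D.
$$
Summing over $i$ gives $|\mathcal S\cap J|\leq C/D$.

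Let $E\in J\setminus\mathcal S$. As $w=L-i\pi N$ on $\R$ and $k_*\neq0$, one of the following cases occurs.

\smallskip\noindent\textbf{Case 1:} $L(E,\theta)>2/q$ for some $\theta$. For this $\theta$ we have $|\Delta(E)|>7$. Since $|\Delta'|\leq C^q$ on $[-3,3]$, the distance from $E$ to the spectrum is at least $C^{-q}\geq\gamma$.

\smallskip\noindent\textbf{Case 2:} $N(E,\cdot)$ varies by more than $2/q$. Then it takes values on both sides of some $l/q$ with $0<l<q$. Let $c_l(\theta)$ be the midpoint of the $l$-th gap. By continuity, $E\in c_l(\T^2)$.

The function $c_l$ is $1$-Lipschitz. By \eqref{X} and Fubini's theorem, there is a horizontal circle that passes within $\epsilon$ of a minimum point of $c_l$ and meets $\mathcal X$ in length at most $\epsilon$. There is likewise a vertical circle near a maximum point. The union of the two circles is connected, so
$$
|c_l(\T^2)\setminus c_l(\T^2\setminus\mathcal X)|\leq4\epsilon .
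$$
Outside a set of energies of measure $4q\epsilon$, we can therefore write $E=c_l(\theta)$ with $\theta\notin\mathcal X$.

\smallskip
We have found $J'\subset J$ with $|J\setminus J'|\leq C/D+4q\epsilon$ such that, for each $E\in J'$, there is $\theta^0$ with
\begin{equation}\label{gap}
\dist\big(E,\sigma(H_{V,\beta,\theta^0})\big)\geq\gamma .
\end{equation}

\medskip\noindent\textbf{STEP 5: Proof of (i).}
Let $\cB=\{\alpha\in\T^d:\ |\alpha-\beta|\leq\gamma^4\}$. It lies within $3/K$ of $\alpha^0$. Let $\alpha\in\cB$ be rationally independent, let $E\in J'$, and put $n_0=\lceil\gamma^{-2}\rceil$. If the first two coordinates of $\theta$ are within $\gamma^2$ of $\theta^0$, then
$$
|V(\theta+l\alpha)-V(\theta^0+l\beta)|\leq3\gamma^2\leq\gamma/2\qquad(|l|\leq n_0).
$$
Proposition \ref{ct} and \eqref{gap} give
$$
\int_{\T^d}\|\cA_{n_0}\|\,d\theta\geq c\gamma^5e^{c/\gamma}.
$$
By \eqref{kot}, $|\cZ_{V,\alpha}\cap J'|\leq C\gamma^{-5}e^{-c/\gamma}$. Also $\cZ_{V,\alpha}\subset[-2-\|V\|_0,2+\|V\|_0]$. Therefore
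$$
|\cZ_{V,\alpha}|\leq4\eta+o(1)\qquad(K\to\infty),
$$
uniformly in $\alpha$. This proves (i).

\medskip\noindent\textbf{STEP 6: Proof of (ii).}
Let $\alpha\in\cB$. We consider three ranges of $k\neq0$.

If $|k|\leq K^\vartheta$, then $|k\cdot(\alpha-\alpha^0)|\leq3K^{\vartheta-1}$. This is $o(\|k\cdot\alpha^0\|)$, because $\vartheta(1+\tau_0)<1$. Hence $\|k\cdot\alpha\|\geq b'/\Phi(|k|)$.

Next let $K^\vartheta<|k|\leq Q^\vartheta$. If $(k_2,\dots,k_d)\neq0$, then \eqref{gen} and $\vartheta(d+2)<1$ give
$$
\|k\cdot\alpha\|\geq K^{-d}Q^{-\vartheta(d+1)}-3Q^{\vartheta-1}\geq1/Q .
$$
Otherwise $0<|k_1|<Q$, and $k_1\beta_1'$ is a multiple of $1/(KQ)$ that is not an integer. Since $|\alpha_1-\beta_1'|\leq D/M+\gamma^4$, we get $\|k\cdot\alpha\|\geq1/(2KQ)$. In both cases, \eqref{sizes} gives
$$
\|k\cdot\alpha\|\geq b/\Phi(K^\vartheta)\geq b/\Phi(|k|).
$$

Finally, the set of $\alpha\in\T^d$ with $\|k\cdot\alpha\|<b/\Phi(|k|)$ for some $|k|>Q^\vartheta$ has measure at most
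$$
\sum_{|k|>Q^\vartheta}\frac{2b}{\Phi(|k|)}\leq Ce^{-\Psi(Q^\vartheta)/2}.
$$
On the other hand,
$$
|\cB|\geq e^{-20dq^2},\qquad q^2\leq e^{4D^3}.
$$
As functions of $K$, the quantities $Q$ and $e^{4D^3}$ have level $2$, while $\Psi(Q^\vartheta)$ has level $3$. So the excluded set has measure less than $|\cB|/2$ for large $K$. Almost every vector is Diophantine, and (ii) follows. This completes the proof of Lemma \ref{key}. \qed

\section{Appendix}
We prove here the KAM step used in Section 3. For matrices, $|\cdot|_r$ is taken to be the maximum of the norms of the entries.

\begin{Proposition}\label{step}
There are $c_0,C_0>0$, depending only on $d$, with the following property. Let $0<r,\gamma\leq1$, $\tau>0$ and $K\geq1$. Let $M:\T^d\to SU(1,1)$ be analytic, with rotation number $\rho\in DC_\alpha(\gamma,\tau)$, and assume that
$$
|M-D_\rho|_r\leq\delta\leq c_0\gamma^2(1+K)^{-2\tau}.
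$$
Put $r_+=r/(4\Omega(K))$. Then there are an analytic map $U:\T^d\to SU(1,1)$ with $\|U-I\|_r\leq C_0\sqrt\delta$, and a real trigonometric polynomial $\psi$ with
\begin{equation}\label{impsi}
|\Im\psi(\theta)|\leq\frac{|\Im\theta|}{4r_+}\qquad(|\Im\theta|\leq r/2),
\end{equation}
such that $M_+=(UD_\psi)(\cdot+\alpha)^{-1}MUD_\psi$ has rotation number $\rho$ and
$$
|M_+-D_\rho|_{r_+}\leq C_0r_+^{-d}e^{-\pi Kr}\delta .
$$
\end{Proposition}
\begin{proof}
Write $u^+=u(\cdot+\alpha)$ and
$$
M=\begin{pmatrix}p&q\\q^*&p^*\end{pmatrix},\qquad U=(1-uu^*)^{-1/2}\begin{pmatrix}1&u\\u^*&1\end{pmatrix}.
$$
The first row $(p',q')$ of $M'=U(\cdot+\alpha)^{-1}MU$ is the product of $\big((1-uu^*)(1-u^+u^{+*})\big)^{-1/2}$ with
$$
\big(p+qu^*-u^+(q^*+p^*u^*),\ \ pu+q-u^+(q^*u+p^*)\big).
$$
Write the last entry as $\mathcal Lu+\mathcal N(u)$, where
$$
\mathcal Lu=e^{2\pi i\rho}u-e^{-2\pi i\rho}u^+ .
$$
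On the ball $|u|_r\leq1$, the map $\mathcal N$ is bounded by $4\delta$ and is $4\delta$-Lipschitz. On the modes $|k|\leq K$, the operator $\mathcal L$ has an inverse of norm at most $(1+K)^\tau/(4\gamma)$.

Hence $u\mapsto-\mathcal L^{-1}\mathcal T_K\mathcal N(u)$ is a contraction of this ball, and its fixed point satisfies $|u|_r\leq\sqrt\delta$. For this $u$ we have $\mathcal Lu+\mathcal N(u)=(1-\mathcal T_K)\mathcal N(u)$. With $\delta'=e^{-\pi Kr}\delta$, it follows that
$$
|q'|_{r/2}\leq C\delta',\qquad|p'-e^{2\pi i\rho}|_r\leq C\delta .
$$

Write $p'=\exp(2\pi i(\rho+f)+b)$, where $f=f^*$, $b=b^*$ and $|f|_r+|b|_r\leq C\delta$. The identity $e^{2b}=p'p'^*=1+q'q'^*$ gives $|b|_{r/2}\leq C\delta'$. Let $\psi$ be the solution with mean zero of
$$
\psi^+-\psi=\mathcal T_Kf-\hat f(0).
$$
It is real, and $|\psi|_r\leq\Omega(K)|f|_r\leq\Omega(K)$. For $|y|\leq r/2$,
$$
|\psi(x+iy)-\psi(x)|\leq|y|\,|\psi|_r\sup_k2\pi|k|e^{-\pi|k|r}\leq|y|\,\Omega(K)/r .
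$$
This proves \eqref{impsi}.

The first row of $M_+$ is
$$
\Big(\exp\big(2\pi i(\rho+\hat f(0)+f-\mathcal T_Kf)+b\big),\ \ q'e^{-2\pi i(\psi^++\psi)}\Big).
$$
We have $|f-\mathcal T_Kf|_{r/2}\leq C\delta'$, and $|\Im\psi|\leq\frac12$ for $|\Im\theta|\leq2r_+$. Therefore
$$
\|M_+-D_{\rho+\hat f(0)}\|_{2r_+}\leq C\delta'.
$$
The conjugacy is homotopic to the identity, so $M_+$ has rotation number $\rho$. By \eqref{rot}, $|\hat f(0)|\leq C\delta'$. Thus $\|M_+-D_\rho\|_{2r_+}\leq C\delta'$, and \eqref{norms} finishes the proof.
\end{proof}

\end{document}
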